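\documentclass[12pt,reqno]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\II}{\mathrm{II}}

\title[Sharp filling inequality]{Sharp filling inequality \\ for mean convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We collapse a domain $X\subset\R^n$, $n\geq 3$, with boundary mean curvature $H\geq n-1$ to codimension two over any given compact set, by a deformation supported in a neighborhood of optimal radius. This proves a localized form of a conjecture of Gromov with the conjectured constant, and gives the sharp bound for the filling radius of $(n-2)$-cycles and, in $\R^3$, of contractible loops.
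\end{abstract}

\maketitle

\section{Introduction}

Let $X\subset \R^n$, $n\geq 3$, be a closed connected domain, possibly unbounded, with smooth non-empty boundary of mean curvature $H\geq n-1$. Here $H$ is the sum of the principal curvatures, so the unit ball has $H=n-1$. We will prove that $X$ can be made $(n-2)$-dimensional over any compact set $Z$ without moving the points at distance more than $1$ from $Z$. Write $d(x)=\dist(x,\partial X)$, and let $N_r(Z)$ be the open $r$-neighborhood of $Z$. All distances are Euclidean.

\begin{theorem}\label{main}
Let $Z\subset X$ be compact and non-empty, let $\delta=\max_Z d$, and let $r>\sqrt{\delta(2-\delta)}$. There exist a compact triangulated neighborhood $M$ of $Z$ in $X$, whose frontier $T$ in $X$ is a subcomplex, and a homotopy $R_t:X\to X$ starting at the identity, such that
\begin{itemize}
\item[(a)] $M\subset N_r(Z)$;
\item[(b)] $R_t$ fixes $(X\setminus M)\cup T$ and maps $M$ to itself;
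\item[(c)] $R_1(M)$ lies in the union of $T$ and the $(n-2)$-skeleton of $M$.
\end{itemize}
In particular, $R_1(X)\cap Z$ has dimension at most $n-2$. If $X$ is not a unit ball, then we can take $r=1$ for every $Z$.
\end{theorem}

A compact strictly mean convex domain has the homotopy type of a complex of dimension at most $n-2$, by the work of Sha \cite{Sha86} and Wu \cite{Wu87}. Gromov \cite[Section 3, Conjecture 2]{Gr19} proposed a quantitative version: if $H\geq n-1$, there should be a continuous map $R:X\to X$ with $(n-2)$-dimensional image and $\dist(x,R(x))\leq const_n$, the expected best constant being $1$. For $n=3$, Wang and Zhu \cite{WaZh21} bounded the Urysohn $1$-width of $X$ by a universal constant, also in the setting of non-negative Ricci curvature. The corresponding width bound for positive scalar curvature goes back to Gromov and Lawson \cite[Section 10]{GrLa83} in dimension three, and appears in \cite{OAI26} in higher dimensions. These results do not give sharp constants.

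Theorem \ref{main} falls short of Gromov's conjecture with constant $1$, which we do not prove. It treats one set $Z$ at a time, and it controls the support of the deformation rather than the distance that points travel inside $M$. It is, however, enough to determine the best constant in the filling radius estimate, the step from which Gromov and Lawson obtained their width bound.

\begin{theorem}\label{filling}
Let $\delta=\sup_X d$ be the inradius of $X$. Suppose that $r>\sqrt{\delta(2-\delta)}$, or that $r=1$ and $X$ is not a unit ball.
\begin{itemize}
\item[(a)] If an $(n-2)$-cycle $\gamma$, with coefficients in any abelian group, bounds in $X$, then it bounds in $X\cap N_r(\gamma)$.
\item[(b)] If $n=3$ and a loop $\gamma$ is contractible in $X$, then it is contractible in $X\cap N_r(\gamma)$.
\item[(c)] If, moreover, the loop in (b) is a smooth simple closed curve in $\partial X$, then it bounds an embedded disc in $X\cap N_r(\gamma)$.
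\end{itemize}
\end{theorem}

In both theorems the radius $\sqrt{\delta(2-\delta)}$ is optimal for every $n\geq3$ and every $\delta\in(0,1]$. The extremal domains are intersections of two unit balls (see Section \ref{sec:sharp}).

Both theorems come from a local version of the theorem of Frankel \cite{Fr66} and Lawson \cite{La70} on the triviality of $\pi_1(X,\partial X)$. In their argument one minimizes length among essential arcs with ends on $\partial X$, and the minimizer can be anywhere in $X$. We instead maximize $(1-\ell)^2-\theta\dist(x,Z)^2$, where $x$ is the midpoint of the arc, $2\ell$ is its length and $\theta$ is slightly less than $1$. The extremal arc stays near $Z$, but may have a corner at $x$. Its two legs are mirror images of each other, so a single family of variations of $x$ detects the full mean curvature at both ends, and the corner causes no loss in the constant.

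The plan of the paper is the following. Section 2 contains the second variation estimate for arcs with a corner. In Section 3 we use it to prove the local Frankel theorem. In Section 4 we convert that theorem into a deformation of $X$, using duality for $n\geq4$ and the loop theorem for $n=3$, deduce Theorem \ref{filling}, and check sharpness.

\section{Mean curvature and distance to the boundary}

\subsection{Inradius estimate.}
Let $p\in\partial X$ and let $a$ be the outward unit normal at $p$. Near $p$ the boundary is parametrized by
\begin{equation}\label{graph}
a^\perp\ni\xi\longmapsto p+\xi-\Big(\tfrac12\II(\xi,\xi)+O(|\xi|^3)\Big)a,
\qquad \tr\II=H(p).
\end{equation}
The following fact is well known (cf.\ \cite{Ka83}).

\begin{lemma}[Inradius Estimate]\label{inradius}
We have $d\leq1$ on $X$. If $d(x)=1$ for some $x\in X$, then $X$ is the unit ball centered at $x$.
\end{lemma}

\begin{proof}
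Let $x$ be an interior point. At a point of $\partial X$ closest to $x$ the principal curvatures are at most $1/d(x)$, so $d(x)\leq 1$. Suppose $d(x)=1$. By the strong maximum principle, $\partial X$ agrees with the unit sphere about $x$ near each of their common points. Hence it contains this sphere, and the connected domain $X$ is the ball.
\end{proof}

\subsection{Second variation of broken arcs.}
Suppose $x=p-\ell a$ with $0<\ell<1$, and suppose that the segment $[x,p]$ meets $\partial X$ only at $p$. Put $w=1-\ell$ and let $\pi$ be the orthogonal projection onto $a^\perp$.

\begin{lemma}\label{leg}
There is a smooth map $P$ from a neighborhood of $x$ to $\partial X$, such that $P(x)=p$, the segments $[z,P(z)]$ lie in $X$, and their lengths $\lambda(z)$ satisfy
\[
\big(1-\lambda(x+v)\big)^2=w^2+2w\langle a,v\rangle+|v|^2+B(\pi v)+O(|v|^3).
\]
Here $B$ is a quadratic form on $a^\perp$ with $\tr B=(H(p)-(n-1))/w\geq0$.
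\end{lemma}

\begin{proof}
Write $v=ta+v'$ with $v'=\pi v$, and let $P(x+v)$ be the point \eqref{graph} with $\xi=v'/w$. The segment $[x,p]$ meets $\partial X$ only at $p$, and does so transversally. Therefore the nearby segments $[z,P(z)]$ lie in $X$. Since $1/w-1=\ell/w$,
\[
P(x+v)-(x+v)=\Big(\ell-t-\frac{\II(v',v')}{2w^2}\Big)a+\frac{\ell}{w}v'+O(|v|^3).
\]
Taking the norm, we get
\[
1-\lambda(x+v)=w+t+\frac{\II(v',v')-\ell|v'|^2}{2w^2}+O(|v|^3).
\]
Squaring gives the expansion with $B(v')=(\II(v',v')-|v'|^2)/w$.
\end{proof}

Now consider two such segments $[x,p_1]$ and $[x,p_2]$ of the same length $\ell$. Denote the corresponding objects by $a_i,\pi_i,P_i,\lambda_i,B_i$.

\begin{proposition}[Corner Estimate]\label{corner}
Let $0<\theta<1$ and let $y\in\R^n$ satisfy $\theta|x-y|<w$. Set
\[
f_i(z)=\big(1-\lambda_i(z)\big)^2-\theta|z-y|^2,\qquad i=1,2.
\]
Then $x$ is not a local maximum of $\min\{f_1,f_2\}$.
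\end{proposition}

\begin{proof}
We have $f_1(x)=f_2(x)$. By Lemma \ref{leg},
\[
f_i(x+v)=f_i(x)+\langle g_i,v\rangle+q_i(v)+O(|v|^3),
\]
where
\[
g_i=2wa_i-2\theta(x-y)\neq0,\qquad q_i(v)=(1-\theta)|v|^2+B_i(\pi_iv).
\]
If the segment $[g_1,g_2]$ misses the origin, then some direction increases both functions to first order. So assume that $\mu_1g_1+\mu_2g_2=0$ with $\mu_i>0$ and $\mu_1+\mu_2=1$. Then $a_1\neq a_2$, and both $g_i$ are normal to the hyperplane $V=(a_1-a_2)^\perp$.

Choose orthonormal vectors $e_1,\dots,e_{n-2}$ perpendicular to $a_1$ and $a_2$, and complete them by a vector $e$ to an orthonormal basis of $V$. The number $s=\langle e,a_1\rangle=\langle e,a_2\rangle$ satisfies $|s|<1$, since $a_1\neq a_2$. Put $e_{n-1}=e/\sqrt{1-s^2}$. Then $\pi_ie_1,\dots,\pi_ie_{n-1}$ is an orthonormal basis of $a_i^\perp$ both for $i=1$ and for $i=2$. Consequently, the form $q=\mu_1q_1+\mu_2q_2$ satisfies
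\[
\sum_{j=1}^{n-1}q(e_j)=(1-\theta)\sum_{j=1}^{n-1}|e_j|^2+\mu_1\tr B_1+\mu_2\tr B_2>0.
\]
Fix $v\in V$ with $q(v)>0$. As $g_1\neq g_2$, there is a vector $\zeta$ for which the two numbers $q_i(v)+\langle g_i,\zeta\rangle$ are equal. Their average with weights $\mu_i$ is $q(v)$. Hence
\[
f_i(x+tv+t^2\zeta)=f_i(x)+t^2q(v)+O(t^3),\qquad i=1,2,
\]
and both functions exceed their value at $x$ for small $t\neq0$.
\end{proof}

\section{Forks and a local Frankel theorem}

Throughout this section we fix a non-empty finite set $Z_0\subset\R^n$ and numbers $\theta,r_0\in(0,1)$. The inequality $H\geq n-1$ will be used only on $\partial X\cap N_1(Z_0)$. Let $\rho=\dist(\cdot,Z_0)$ and $c=1-\theta r_0^2$. For $x\in\R^n$ and $0\leq\ell<1$ define
\[
\Phi(x,\ell)=(1-\ell)^2-\theta\rho(x)^2.
\]
Consider the open set
\begin{equation}\label{U}
U=\{x\in\R^n:\ d(x)<1,\ \Phi(x,d(x))>c\}\subset N_{r_0}(Z_0).
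\end{equation}
Then $Y=U\cap X$ is a manifold with boundary $\partial Y=U\cap\partial X$.

\begin{theorem}[Local Frankel Theorem]\label{frankel}
The pair $(Y,\partial Y)$ is $1$-connected. That is, every point of $Y$ is joined to $\partial Y$ by a path in $Y$, and every path in $Y$ with ends on $\partial Y$ is homotopic in $Y$, with fixed ends, to a path in $\partial Y$.
\end{theorem}

\subsection{Forks.}
We first check that $\Phi$ increases along short paths to the boundary.

\begin{lemma}\label{monotone}
Suppose $\Phi(x,\ell)>c$.
\begin{itemize}
\item[(a)] We have $\rho(x)<1-\ell$.
\item[(b)] If $0<s\leq\ell$ and $|x'-x|\leq s$, then $\Phi(x',\ell-s)>\Phi(x,\ell)$.
\item[(c)] Every path in $X$ of length at most $\ell$ from $x$ to $\partial X$ lies in $Y$.
\end{itemize}
\end{lemma}

\begin{proof}
The assumption gives $\rho(x)<r_0<1$. Therefore
\[
(1-\ell)^2>\theta\rho(x)^2+1-\theta>\rho(x)^2,
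\]
which is (a). By (a),
\[
\Phi(x',\ell-s)\geq(1-\ell+s)^2-\theta(\rho(x)+s)^2>\Phi(x,\ell).
\]
For (c), the point $x'$ at arclength $s$ along the path has $d(x')\leq\ell-s$. Since $\Phi$ is decreasing in its second argument, $\Phi(x',d(x'))\geq\Phi(x,\ell)>c$.
\end{proof}

\begin{definition}
A \emph{fork} consists of a point $x\in X$, a number $\ell\in[0,1)$ with $\Phi(x,\ell)>c$, and two paths $\alpha_1,\alpha_2$ in $X$ from $x$ to $\partial X$, each of length at most $\ell$. We call $x$ the \emph{vertex}, $\alpha_1$ and $\alpha_2$ the \emph{legs}, and $\Phi(x,\ell)$ the \emph{value} of the fork.
\end{definition}

By Lemma \ref{monotone}(c), the arc $\alpha_1^{-1}\alpha_2$ lies in $Y$. We say that the fork is \emph{essential} if this arc is not homotopic in $Y$, with fixed ends, to a path in $\partial Y$. This property is invariant under homotopies in which the ends slide along $\partial Y$. In particular, it is locally constant in the uniform topology.

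\begin{proposition}\label{noforks}
There are no essential forks.
\end{proposition}

\begin{proof}
Suppose there are, and take a sequence of essential forks whose values tend to the supremum. The vertices lie in $N_1(Z_0)$, and $\ell\leq1-\sqrt c$. By the Arzel\`a--Ascoli theorem a subsequence converges uniformly, after reparametrization. The limit has value greater than $c$, so it is a fork, and it is essential. Thus there is an essential fork $(x,\ell,\alpha_1,\alpha_2)$ of maximal value. Necessarily $\ell>0$. We parametrize the legs by arclength.

\vspace{0.1in}
\textbf{The legs cannot be shortened.}
We claim that in any essential fork with the same $x$ and $\ell$, both legs have length exactly $\ell$. If both were shorter, we could raise the value by decreasing $\ell$. If they had lengths $\ell$ and $\ell-2s$ with $s>0$, we could move the vertex by arclength $s$ along the longer leg. This leaves the arc unchanged and gives both legs length $\ell-s$, so it raises the value by Lemma \ref{monotone}(b). This proves the claim.

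\vspace{0.1in}
\textbf{The legs are normal segments.}
Suppose $\alpha_1(s)\in\partial X$ for some $s\in[0,\ell)$. This point divides the arc into two arcs with ends on $\partial Y$. One of them comes from the fork with legs $\alpha_1|_{[0,s]}$ and $\alpha_2$, which is not essential by the claim. The other is $\alpha_1|_{[s,\ell]}$. We regard it as a fork with vertex $\alpha_1(\frac{\ell+s}2)$ and legs of length $\frac{\ell-s}{2}$. By Lemma \ref{monotone}(b) its value exceeds $\Phi(x,\ell)$, so it is not essential either. Then the whole arc is homotopic into $\partial Y$, a contradiction.

Hence $\alpha_1$, and likewise $\alpha_2$, lies in the interior of $X$ except for its endpoint $p_i$. By the claim, $\alpha_i$ cannot be shortened by a small deformation, so it is a straight segment. It is orthogonal to $\partial X$, because otherwise $d(\alpha_i(\ell-\eps))<\eps$ for small $\eps>0$, and we could shorten its last piece.

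\vspace{0.1in}
\textbf{Moving the vertex.}
Let $y\in Z_0$ be a point closest to $x$. By Lemma \ref{monotone}(a), we have $\theta|x-y|<1-\ell$. So Proposition \ref{corner} gives points $z$ arbitrarily close to $x$ with $\min\{f_1(z),f_2(z)\}>\Phi(x,\ell)$. Put $\ell'=\max\{\lambda_1(z),\lambda_2(z)\}$. Since $\rho(z)\leq|z-y|$,
\[
\Phi(z,\ell')\geq\min\{f_1(z),f_2(z)\}>\Phi(x,\ell).
\]
For $z$ close to $x$, the segments $[z,P_1(z)]$ and $[z,P_2(z)]$ form an essential fork with value $\Phi(z,\ell')$. This contradicts maximality.
\end{proof}

\subsection{From forks to arbitrary paths.}

\begin{proof}[Proof of Theorem \ref{frankel}]
For each $x\in Y$ choose a shortest segment $\sigma_x$ from $x$ to $\partial X$. It lies in $Y$ by Lemma \ref{monotone}(c), which proves the first assertion.

Let $\beta:[0,1]\to Y$ have its ends on $\partial Y$. We may assume that $\beta$ is smooth. Let $b(t)\in\pi_1(Y,\partial Y,\beta(0))$ be the class of $\beta|_{[0,t]}$ followed by $\sigma_{\beta(t)}$. Fix $t$, and pick $\ell\in(d(\beta(t)),1)$ with $\Phi(\beta(t),\ell)>c$. For $t'$ near $t$, the path that follows $\beta$ from $\beta(t)$ to $\beta(t')$ and then follows $\sigma_{\beta(t')}$ has length less than $\ell$. Together with $\sigma_{\beta(t)}$ it forms a fork, so $b(t')=b(t)$ by Proposition \ref{noforks}.

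Thus $b$ is constant. Since $b(0)$ is trivial and $b(1)$ is the class of $\beta$, the theorem follows.
\end{proof}

\section{Collapsing and the proof of Theorem \ref{main}}

\subsection{Collapsing a $1$-connected pair.}
The next statement is standard topology. We include a proof because we need it relative to a part of the boundary.

\begin{proposition}\label{collapse}
Let $M\subset\R^n$, $n\geq3$, be a compact $n$-dimensional $C^2$ submanifold with corners. Suppose $\partial M=S\cup T$, where $S$ and $T$ are compact $(n-1)$-manifolds that meet along their common boundary, and suppose $(M,S)$ is $1$-connected. Triangulate $M$ so that $T$ is a subcomplex, and let $L$ be the union of $T$ and the $(n-2)$-skeleton. Then the identity of $M$ is homotopic, relative to $T$, to a map into $L$.
\end{proposition}

\begin{proof}
We may assume that $M$ is connected. Then $S$ is non-empty and connected, and $\pi_1(S)\to\pi_1(M)$ is onto.

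\vspace{0.1in}
\textbf{1. The case $n\geq4$.}
The pair $(M,L)$ is $(n-2)$-connected. In particular $\pi_1(L)=\pi_1(M)$, and for $k\geq n-1\geq3$ the abelian group $\Pi_k=\pi_k(M,L)$ defines a local system on $M$. The obstructions to the required homotopy lie in $H^k(M,T;\Pi_k)$ for $k=n-1,n$. By Poincar\'e--Lefschetz duality,
\[
H^k(M,T;\Pi_k)\cong H_{n-k}(M,S;\Pi_k).
\]
These groups vanish, since $n-k\leq1$ and $(M,S)$ is $1$-connected.

\vspace{0.1in}
\textbf{2. The case $n=3$.}
If $\pi_1(S)\to\pi_1(M)$ is not injective, the loop theorem gives a properly embedded disc $D\subset M$ whose boundary is an essential curve in the interior of $S$. Cut $M$ along $D$, and replace $S$ by the compressed surface. The surface $T$ does not change.

Every loop in $M$ is homotopic into $S$, so $D$ separates $M$ if and only if $\partial D$ separates $S$. By van Kampen's theorem, $\pi_1(M)$ is $G_1*G_2$ in the separating case and $G_1*\mathbb Z$ otherwise, where the $G_i$ are the fundamental groups of the pieces. The image of $\pi_1(S)$ is $G_1'*G_2'$ or $G_1'*\mathbb Z$ respectively, where $G_i'\subset G_i$ is the image of the fundamental group of the corresponding compressed surface. Surjectivity forces $G_i'=G_i$. So each piece again satisfies our hypothesis.

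The compact surface $S$ can be compressed only finitely many times. We arrive at pieces $M_j\subset\R^3$ with $\partial M_j=S_j\cup T_j$, where $S_j$ is connected and $\pi_1(S_j)\to\pi_1(M_j)$ is an isomorphism. By Alexander's theorem the pieces contain no fake $3$-cells.

If $S_j$ is neither a disc nor a sphere, Stallings' product theorem \cite[Theorem 10.2]{He76} says that $M_j$ is $S_j\times[0,1]$ with finitely many open balls removed, and $S_j=S_j\times\{0\}$. If $S_j$ is a disc or a sphere, then $M_j$ is simply connected, so it is a ball with finitely many open balls removed. In all cases $M_j$ deformation retracts onto the union of $T_j$ and a finite graph.

We recover $M$ from the pieces by attaching $1$-handles. Hence $M$ is homotopy equivalent, relative to $T$, to a complex obtained from $T$ by attaching cells of dimension at most $1$. The proposition follows by cellular approximation.
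\end{proof}

\subsection{Construction of the deformation.}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{inradius} we have $\delta\leq1$. If $\delta=1$, then $X$ is a unit ball whose center lies in $Z$, and $r>1$. In this case we take $M=X$ and contract it to a vertex. If $X$ is not a unit ball, then $\delta<1$, so $r=1$ is allowed. From now on we assume that $\delta<1$.

The set $Y$ of Section 3 could have a wild frontier, so we first perturb $X$. Fix a closed ball $\mathcal B$ containing $N_3(Z)$. A homothety with ratio slightly less than $1$ makes the inequality $H\geq n-1$ strict. Next, approximate a defining function of the domain by a polynomial, in $C^2$ on a larger ball, and cut off the change outside $\mathcal B$. The resulting domain is the image of $X$ under a diffeomorphism that is as close to the identity on $\mathcal B$ as we like. Its intersection with $\mathcal B$ is semialgebraic, and its boundary has $H\geq n-1$ in $\mathcal B$.

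Conjugation by this diffeomorphism changes $\delta$ and the distances near $Z$ by arbitrarily small amounts. The inequalities $\delta<1$ and $r>\sqrt{\delta(2-\delta)}$ are strict, and the rest of the proof uses the curvature bound only in $N_1(Z)$. We may therefore assume that $X\cap\mathcal B$ is semialgebraic and that $N_2(Z)\subset\mathcal B$.

Choose $r_0<\min\{r,1\}$, $\theta<1$ and $\eta$, all positive, such that
\[
\theta r_0^2>\delta(2-\delta)+\theta\eta^2.
\]
Let $Z_0\subset Z$ be a finite $\eta$-net, and define $U$ and $Y$ as in \eqref{U}. For $x\in Z$,
\[
\Phi(x,d(x))\geq(1-\delta)^2-\theta\eta^2>1-\theta r_0^2=c.
\]
Thus $Z\subset Y\subset N_r(Z)$.

The definition of $U$ involves only $\partial X\cap N_2(Z)$, so $U$ is a bounded open semialgebraic set. Every closed semialgebraic set is the zero set of a semialgebraic $C^2$ function, and such a function has finitely many critical values on any semialgebraic submanifold (see \cite[Section 4]{DrMi96}). Take such a function $\varphi\geq0$ with $U=\{\varphi>0\}$. Choose $0<\eps<\min_Z\varphi$ so that neither $\varphi|_U$ nor $\varphi|_{\partial Y}$ has a critical value in $(0,\eps]$. Set
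\[
M=X\cap\{\varphi\geq\eps\},\qquad S=M\cap\partial X,\qquad T=X\cap\{\varphi=\eps\}.
\]
Then $M$ is a compact manifold with corners and $\partial M=S\cup T$. It is a neighborhood of $Z$ in $X$ with frontier $T$, and it satisfies (a).

On $Y\cap\{\varphi\leq\eps\}$ there is a vector field, tangent to $\partial Y$, along which $\varphi$ increases at unit rate. Its flow retracts $(Y,\partial Y)$ onto $(M,S)$. So $(M,S)$ is $1$-connected by Theorem \ref{frankel}. Proposition \ref{collapse} gives a homotopy of $M$ that fixes $T$. Extending it by the identity, we obtain $R_t$ satisfying (b) and (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{filling}]
We identify $\gamma$ with its compact support when measuring distances. Let
\[
Z=\{x\in X:\ \dist(x,\gamma)=r\}.
\]
If $Z$ is empty, then $X\subset N_r(\gamma)$ and there is nothing to prove. Otherwise apply Theorem \ref{main} to $Z$ and $r$. This is allowed because $\delta(2-\delta)$ is increasing on $[0,1]$.

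Let $X_0=(X\setminus M)\cup T$, and let $X_1$ be the union of $X_0$ and the $(n-2)$-skeleton of $M$. Since $N_r(Z)$ misses $\gamma$, we have $\gamma\subset X_0$. Since $X_0$ misses $Z$, the set $X_0\cap N_r(\gamma)$ is open and closed in $X_0$. It is therefore enough to fill $\gamma$ in $X_0$.

The map $R_1:X\to X_1$ fixes $X_0$, so it takes a filling of $\gamma$ in $X$ to a filling in $X_1$. The space $X_1$ is obtained from $X_0$ by attaching cells of dimension at most $n-2$. Hence $H_{n-1}(X_1,X_0)=0$ with any coefficients, and $H_{n-2}(X_0)\to H_{n-2}(X_1)$ is injective. This proves (a).

If $n=3$, the attached cells are vertices and edges, so $\pi_1(X_0)\to\pi_1(X_1)$ is injective for every base point. This proves (b). Part (c) follows from (b) and Dehn's lemma in the $3$-manifold $X\cap N_r(\gamma)$.
\end{proof}

\subsection{Sharpness.}\label{sec:sharp}
Fix $\delta\in(0,1]$ and a unit vector $e$. Let $K$ be the intersection of the closed unit balls centered at $\pm(1-\delta)e$. It has inradius $\delta$. The set $\gamma=\partial K\cap e^\perp$ is a round $(n-2)$-sphere of radius $\sqrt{\delta(2-\delta)}$, and it bounds a flat disc in $K$. It links the line $\R e$, so every filling of $\gamma$ contains a point at distance at least $\sqrt{\delta(2-\delta)}$ from $\gamma$.

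To obtain smooth examples, convolve the support function of $K$ with positive smooth probability densities on $SO(n)$ that concentrate at the identity. The radii of curvature of $K$ lie in $[0,1]$, so those of the resulting convex bodies lie in $(0,1]$. These bodies are smooth, have $H\geq n-1$, and converge to $K$. Their inradii converge to $\delta$, and the sections of their boundaries by $e^\perp$ converge to $\gamma$ and link $\R e$. Hence $\sqrt{\delta(2-\delta)}$ cannot be replaced in Theorem \ref{filling} by any continuous function of $\delta$ that is smaller somewhere. The same is true of Theorem \ref{main}, from which Theorem \ref{filling} was deduced with the same radius.

\end{document}
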